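\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\V{{\mathcal V}}
\def\W{{\mathcal W}}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\co}{\operatorname{co}}

\begin{document}

\title{Explicit convex bodies at large Banach--Mazur distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It has been an open problem to exhibit explicit symmetric convex bodies in $\R^n$ whose Banach--Mazur distance is of larger order than $\sqrt n$. We solve this problem. For $n=d^2$, let $K_n$ be the unit ball of the trace norm on $d\times d$ matrices, and let $L_n$ be the convex hull of a dual BCH code with at most $8n^2$ words. We show that
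$$ c\,\frac{n^{3/4}}{\log n}\ls d_{BM}(K_n,L_n)\ls n^{3/4},$$
where $c>0$ is an absolute constant. There are such examples in every dimension, and pairs of polytopes at distance $n^{3/4-\varepsilon}$ can be produced in deterministic polynomial time.

We then construct explicit normed spaces on which every bounded operator is close to a multiple of the identity. Their basis constants are at least $cn^{1/24}/\log n$.
\end{abstract}

\section{Introduction}

Let $K$ and $L$ be symmetric convex bodies in $\R^n$. Their {\it Banach--Mazur distance} is
$$d_{BM}(K,L):=\inf\{\lambda:\ K\subseteq TL\subseteq \lambda K \ \text{ for some } T\in GL_n\}.$$
By John's theorem every symmetric convex body is within distance $\sqrt n$ of the Euclidean ball, so $d_{BM}(K,L)\ls n$. In 1981 Gluskin (\cite{G1}) proved that this bound has the right order: two independent random polytopes with a suitable number of vertices are, with high probability, at distance at least $cn$.

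Gluskin's proof is a union bound over a net of operators, and it does not identify a single pair of bodies at large distance. The classical examples stop at $\sqrt n$. For instance, any two $n$-dimensional spaces with a $1$-symmetric basis are within distance $C\sqrt n$ (\cite{TJ1}; see \cite{TJ2} for the general theory). This leads to the following problem.

\smallskip
\noindent{\bf Problem.} Find explicit symmetric convex bodies $K_n,L_n$ in $\R^n$, or an efficient algorithm producing them, such that $d_{BM}(K_n,L_n)/\sqrt n$ is unbounded.
\smallskip

\noindent It is listed as open in the survey of Lassak and Szarek of November 2026 (\cite[Section 3.2]{LS}). See \cite{Sz3} for a discussion of derandomization in this area.

Random polytopes also solved the finite dimensional basis problem. Gluskin (\cite{G2}) and Szarek (\cite{Sz1}) found $n$-dimensional spaces in which every projection of rank about $n/2$ has large norm, and the basis constant can be of order $\sqrt n$. Szarek (\cite{Sz2}) went on to construct spaces with ``few'' operators. We are not aware of explicit spaces of this kind whose basis constants grow like a power of the dimension.

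In this article we give explicit examples for both questions. They are built from the duals of the extended binary BCH codes. Let $m\gr2$ and $t\gr1$. Let $q$ be the least power of two with $q\gr m$, fix distinct elements $x_1,\dots,x_m$ of the field $\F_q$, and let $\Tr:\F_q\to\F_2$ be the trace. Put
$$\V(m,t):=\Big\{\pm\frac1{\sqrt m}\Big((-1)^{\Tr(a_1x_i+a_2x_i^3+\dots+a_tx_i^{2t-1})}\Big)_{i=1}^m:\ a_1,\dots,a_t\in\F_q\Big\}.$$
This is a symmetric set of at most $2q^t$ unit vectors in $\R^m$.

Given $n\gr4$, let $d=\lfloor\sqrt n\rfloor$ and write $\R^n=M_d\oplus\R^{n-d^2}$, where $M_d$ is the space of real $d\times d$ matrices. With $\|\cdot\|_{S_1}$ denoting the trace norm, define
$$K_n:=\Big\{(M,z):\ \|M\|_{S_1}+\sum_i|z_i|\ls1\Big\},\qquad L_n:=\co\V(n,2).$$
The polytope $L_n$ has at most $8n^2$ vertices. Our first result solves the Problem.

\begin{theorem}
For every $n\gr4$,
$$c\,\frac{n^{3/4}}{\log n}\ls d_{BM}(K_n,L_n)\ls\sqrt3\,n^{3/4},\leqno(1.1)$$
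where $c>0$ is an absolute constant.
\end{theorem}

The body $K_n$ may be replaced by a polytope. Let $P_{n,t}$ be the convex hull of the rank one matrices $u\otimes u'$, with $u,u'\in\V(d,t)$, and of the vectors $\pm e_i$ of the summand $\R^{n-d^2}$. It has at most $3(4n)^t$ vertices.

\begin{theorem}
For every $n\gr4$ and $t\gr1$,
$$d_{BM}(P_{n,t},L_n)\gr\frac{n^{3/4-1/t}}{46\,t}.\leqno(1.2)$$
\end{theorem}

\noindent For fixed $t$ the vertices of both polytopes can be listed in time polynomial in $n$. Thus the algorithmic form of the Problem is solved as well.

Our last result concerns operators on a single space. We write $\|T\|_Q$ for the norm of $T$ as an operator on the space with unit ball $Q$.

\begin{theorem}
Let $n=2\cdot64^k$, $k\gr1$. The symmetric polytope $Q=Q_n\subset\R^n$ defined by $(5.1)$ has at most $n^{10}$ vertices, and for every linear map $T$ on $\R^n$ there is $\alpha\in\R$ with
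$$\|T-\alpha I\|_{S_1}\ls Cn^{23/24}(\log n)\,\|T\|_{Q}.\leqno(1.3)$$
Consequently, every projection $P$ of rank $s$ satisfies
$$\|P\|_{Q}\gr c\,\frac{\min\{s,n-s\}}{n^{23/24}\log n},\leqno(1.4)$$
and the basis constant of $(\R^n,\|\cdot\|_Q)$ is at least $c'n^{1/24}/\log n$. Here $C,c,c'>0$ are absolute constants.
\end{theorem}

\noindent The exponents $3/4$ and $1/24$ are smaller than the exponents $1$ and $1/2$ of the random constructions. We do not know explicit examples of optimal order.

One step of our method resembles the work of Koldobsky, Paouris and Zymonopoulou on intersection bodies (\cite{KPZ}). They cover a convex body by $N\ls e^k$ pieces and replace the union of the pieces by a $k$-radial sum of ellipsoids. This costs only a factor $N^{1/k}$, and the power sum belongs to a class in which one can compute. We make the same replacement for support functions. The power sum is then a polynomial of degree $2t$, and this remains so after any linear change of variables. Its average over a set with $2t$-wise independent coordinates is therefore under control for all operators at once, and this takes the place of Gluskin's union bound. When there are too many pieces, we first reduce to a few of them (Lemma 4.1).

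Several ingredients are borrowed. Estimating $T$ and $T^{-1}$ separately is Gluskin's scheme. Norms were approximated by polynomials in \cite{Ba}, and the use of BCH codes as sources of limited independence goes back to \cite{ABI}. Lemma 3.4 is the noncommutative Khintchine inequality of Lust-Piquard and Pisier (\cite{LP}), proved by the truncation argument of Haagerup and Musat (\cite{HM}). Random polytopes were compared with Schatten balls, in the sense of volume ratio, in \cite{GMP}. Finally, encoding operators by their graphs, as we do in Section 5, is a standard device of representation theory (see \cite{Br}).

Section 2 fixes the notation and records the properties of the codes. Theorems 1.1 and 1.2 are proved in Section 3, and Theorem 1.3 in Sections 4 and 5. Section 6 contains further remarks and questions.

\section{Notation and Definitions}

The scalar product and the Euclidean norm are denoted by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$. The Euclidean unit ball is $B_2^n$, and $P_F$ is the orthogonal projection onto a subspace $F$. A body $K$ is symmetric if $K=-K$, and its support function is $h_K(y)=\max_{x\in K}\langle x,y\rangle$. We write $u\otimes v$ for the matrix $(u_iv_j)$. The space $M_d$ is Euclidean with the scalar product $\langle A,B\rangle=\tr(A^*B)$.

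For a linear map $T$ between Euclidean spaces, $\|T\|_{op}$, $\|T\|_{HS}$ and $\|T\|_{S_1}$ are the $\ell_\infty$, $\ell_2$ and $\ell_1$ norms of its sequence of singular values. A {\it contraction} is a linear map $W$ with $\|W\|_{op}\ls1$. Recall that
$$\|T\|_{S_1}=\max\{\tr(W^*T):\ W\text{ a contraction}\}\ls\sqrt{\operatorname{rank}T}\,\|T\|_{HS}.\leqno(2.1)$$
For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. The {\it basis constant} of a space is the infimum, over all its bases, of the largest norm of a partial sum projection.

By a random element of $\V(m,t)$ we mean the vector obtained by choosing the sign and $a_1,\dots,a_t$ independently and uniformly. The following facts are well known.

\begin{lemma}
{\rm(i)} If $u$ is a random element of $\V(m,t)$, then any $2t$ or fewer coordinates of $\sqrt m\,u$ are independent symmetric signs.

\noindent{\rm(ii)} If $m$ is a power of two, $v,v'\in\V(m,t)$ and $v'\ne\pm v$, then $|\langle v,v'\rangle|\ls2t/\sqrt m$.
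\end{lemma}

\noindent{\it Proof.} (i) Let $f$ be a uniformly random polynomial over $\F_q$ of degree at most $2t-1$. By Lagrange interpolation, its values at any $2t$ or fewer distinct points are independent and uniform. Since $\Tr(ax^{2j})=\Tr(\sqrt a\,x^j)$, the monomials of positive even degree can be absorbed into those of odd degree. The resulting coefficients are still independent and uniform, and the constant term gives an independent uniform sign. So $((-1)^{\Tr f(x_i)})_i$ has the same distribution as $\sqrt m\,u$.

(ii) We have $m\langle v,v'\rangle=\pm\sum_{x\in\F_m}(-1)^{\Tr g(x)}$, where $g$ is a nonzero polynomial of odd degree at most $2t-1$. Weil's theorem (\cite[Theorem 5.38]{LN}) bounds the absolute value of such a sum by $(\deg g-1)\sqrt m$. $\hfill\Box$

\begin{lemma}
Let $u,u'$ be independent random elements of $\V(m,t)$. Then $\E\,u\otimes u=I/m$, and for all $y\in\R^m$ and $M\in M_m$,
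$$\big(\E\langle u,y\rangle^{2t}\big)^{\frac1{2t}}\ls\sqrt{\frac{2t}m}\,\|y\|_2,\qquad
\big(\E\langle u\otimes u',M\rangle^{2t}\big)^{\frac1{2t}}\ls\frac{2t}m\,\|M\|_{HS}.\leqno(2.2)$$
Moreover, $\E\langle u\otimes u',M\rangle^2=\|M\|_{HS}^2/m^2$.
\end{lemma}

\noindent{\it Proof.} By Lemma 2.1(i), the moments of $\sqrt m\,u$ up to order $2t$ are those of independent signs. This gives the two identities, and Khintchine's inequality gives the first estimate in (2.2). For the second, apply the first with $y=Mu'$. If $y_1,\dots,y_m$ are the rows of $M$, then Minkowski's inequality gives
$$\big(\E\|Mu'\|_2^{2t}\big)^{\frac1t}\ls\sum_i\big(\E\langle u',y_i\rangle^{2t}\big)^{\frac1t}\ls\frac{2t}m\|M\|_{HS}^2,$$
and the estimate follows. $\hfill\Box$

\section{On the distance between the trace class and the convex hull of a code}

We will show that an operator between the two spaces has small singular values, in whichever direction it acts. In one direction we use that $L_n$ has few vertices. In the other we use that the trace norm can be estimated through fourth moments.

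The first lemma is the replacement of a maximum by a power sum, as in \cite[Lemma 3.4]{KPZ}.

\begin{lemma}
Let $\xi$ be a random vector in $\R^m$ with $(\E\langle\xi,y\rangle^{2t})^{1/2t}\ls\sigma\|y\|_2$ for all $y$. Then for all $w_1,\dots,w_N\in B_2^n$ and every contraction $W:\R^m\to\R^n$,
$$\E\max_{i\ls N}|\langle W\xi,w_i\rangle|\ls N^{\frac1{2t}}\sigma.\leqno(3.1)$$
\end{lemma}

\noindent{\it Proof.} The left hand side is at most $\big(\sum_i\E\langle\xi,W^*w_i\rangle^{2t}\big)^{1/2t}$, and $\|W^*w_i\|_2\ls1$. $\hfill\Box$

\smallskip
The next lemma turns such averages into bounds for singular values.

\begin{lemma}
Let $\xi$ be a random vector in $\R^m$ with $\E\,\xi\otimes\xi=I/m$, and let $K$ be a symmetric convex body in $\R^n$. Suppose that $T:\R^m\to\R^n$ is linear and $T\xi\in\lambda K$ almost surely. Then for every subspace $F$ of $\R^n$,
$$\|P_FT\|_{S_1}\ls m\lambda\,\sup_W\E\,h_K(W\xi),\leqno(3.2)$$
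where the supremum is over all contractions $W:\R^m\to F$.
\end{lemma}

\noindent{\it Proof.} By (2.1) there is a contraction $W:\R^m\to F$ with
$$\|P_FT\|_{S_1}=\tr(W^*T)=m\,\E\langle T\xi,W\xi\rangle.$$
It remains to note that $\langle T\xi,W\xi\rangle\ls\lambda h_K(W\xi)$. $\hfill\Box$

\begin{proposition}
Let $A:M_d\to\R^n$ be linear, with $A(u\otimes u')\in L_n$ for all $u,u'\in\V(d,t)$. Then
$$\|A\|_{S_1}\ls4t\,d\,n^{1/t}.\leqno(3.3)$$
\end{proposition}

\noindent{\it Proof.} Take $\xi=u\otimes u'$, where $u,u'$ are independent random elements of $\V(d,t)$. By Lemma 2.2, this vector satisfies the assumption of Lemma 3.2 with $m=d^2$, and that of Lemma 3.1 with $\sigma=2t/d$. The body $L_n$ has at most $4n^2$ pairs of opposite vertices. Hence, for every contraction $W$,
$$\E\,h_{L_n}(W\xi)\ls(4n^2)^{\frac1{2t}}\,\frac{2t}d\ls\frac{4t\,n^{1/t}}d.$$
Now apply (3.2) with $F=\R^n$. $\hfill\Box$

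\smallskip
For the opposite direction we need the noncommutative Khintchine inequality. We include the argument of \cite{HM} to show that it uses only $4$-wise independence. For a sequence $G=(G_1,\dots,G_n)$ in $M_d$ put
$$[G]:=\max\Big\{\Big\|\sum_iG_iG_i^*\Big\|_{op},\ \Big\|\sum_iG_i^*G_i\Big\|_{op}\Big\}^{1/2}.$$

\begin{lemma}
Let $\varepsilon_1,\dots,\varepsilon_n$ be symmetric signs, any four of which are independent. Then for all $B_i,G_i\in M_d$,
$$\sum_i\langle B_i,G_i\rangle\ls2\,[G]\ \E\Big\|\sum_i\varepsilon_iB_i\Big\|_{S_1}.\leqno(3.4)$$
\end{lemma}

\noindent{\it Proof.} Let $\beta<\infty$ be the supremum of $\sum_i\langle B_i,G_i\rangle$ over all $G$ with $[G]\ls1$. Fix such a $G$, and put $Y=\sum_i\varepsilon_iG_i$ and $Z=\sum_i\varepsilon_iB_i$. By $4$-wise independence,
$$\E(YY^*)^2=\Big(\sum_iG_iG_i^*\Big)^2+\sum_{i,j}G_iG_j^*G_jG_i^*+\sum_{i,j}(G_iG_j^*)^2-2\sum_i(G_iG_i^*)^2.$$
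The first two terms on the right are $\preceq I$. The third is symmetric, and by the Cauchy--Schwarz inequality
$$\sum_{i,j}\langle(G_iG_j^*)^2x,x\rangle=\sum_{i,j}\langle G_iG_j^*x,G_jG_i^*x\rangle\ls\sum_{i,j}\|G_iG_j^*x\|_2^2\ls\|x\|_2^2.$$
Therefore $\E(YY^*)^2\preceq3I$. In the same way, $\E(Y^*Y)^2\preceq3I$.

Using the singular value decomposition, write $Y=Y'+Y''$, where each singular value $s$ of $Y$ is replaced by $\min\{s,1\}$ in $Y'$ and by $(s-1)_+$ in $Y''$. Since $(s-1)_+\ls s^2/4$, we have
$$Y''Y''^*\preceq\tfrac1{16}(YY^*)^2,\qquad Y''^*Y''\preceq\tfrac1{16}(Y^*Y)^2.$$
Put $R_i=\E\,\varepsilon_iY''$. The $\varepsilon_i$ are orthonormal, so Bessel's inequality gives, for every $x\in\R^d$,
$$\sum_i\|R_i^*x\|_2^2\ls\E\|Y''^*x\|_2^2\ls\tfrac3{16}\|x\|_2^2.$$
The same holds for $\sum_i\|R_ix\|_2^2$, and so $[R]\ls1/2$. As $\|Y'\|_{op}\ls1$, we obtain
$$\sum_i\langle B_i,G_i\rangle=\E\langle Z,Y\rangle=\E\langle Z,Y'\rangle+\sum_i\langle B_i,R_i\rangle\ls\E\|Z\|_{S_1}+\frac\beta2.$$
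Taking the supremum over $G$ gives $\beta\ls2\,\E\|Z\|_{S_1}$. $\hfill\Box$

\begin{proposition}
Let $B:\R^n\to M_d$ be linear, and suppose that the matrix $Bv$ has trace norm at most $\lambda$ for every $v\in\V(n,2)$. Then, as a map between Euclidean spaces,
$$\|B\|_{S_1}\ls2\lambda\sqrt{nd}.\leqno(3.5)$$
\end{proposition}

\noindent{\it Proof.} Choose a contraction $W:\R^n\to M_d$ with $\|B\|_{S_1}=\tr(W^*B)$. Put $B_i=Be_i$ and $G_i=We_i$, so that $\|B\|_{S_1}=\sum_i\langle B_i,G_i\rangle$. For a unit vector $x\in\R^d$,
$$\sum_{i=1}^n\|G_i^*x\|_2^2=\sum_{j=1}^d\sum_{i=1}^n\langle We_i,x\otimes e_j\rangle^2=\sum_{j=1}^d\|W^*(x\otimes e_j)\|_2^2\ls d.$$
Using $e_j\otimes x$ instead, we get $\sum_i\|G_ix\|_2^2\ls d$. Thus $[G]\ls\sqrt d$.

Let $v$ be a random element of $\V(n,2)$ and put $\varepsilon=\sqrt n\,v$. By Lemma 2.1(i), any four coordinates of $\varepsilon$ are independent symmetric signs. The matrix $\sum_i\varepsilon_iB_i=\sqrt n\,Bv$ has trace norm at most $\lambda\sqrt n$, so (3.5) follows from (3.4). $\hfill\Box$

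\medskip
\noindent{\it Proof of Theorems 1.1 and 1.2:} Let $K$ be any symmetric convex body with $P_{n,t}\subseteq K\subseteq K_n$, and suppose that $K\subseteq TL_n\subseteq\lambda K$. Let $J:M_d\to\R^n$ be the inclusion, and put
$$A=T^{-1}J,\qquad B=J^*T.$$
Since $P_{n,t}\subseteq TL_n$, Proposition 3.3 applies to $A$. Since $TL_n\subseteq\lambda K_n$, Proposition 3.5 applies to $B$.

Now $BA$ is the identity of $M_d$. So, if $s_1,\dots,s_{d^2}$ are the singular values of $A$, then the restriction of $B$ to the range of $A$ has singular values $1/s_i$. By the Cauchy--Schwarz inequality,
$$d^4\ls\Big(\sum_is_i\Big)\Big(\sum_i\frac1{s_i}\Big)\ls\|A\|_{S_1}\|B\|_{S_1}\ls8t\lambda\,d^{3/2}\,n^{1/2+1/t}.$$
As $d\gr\sqrt n/2$ and $8\cdot2^{5/2}<46$, we conclude that
$$d_{BM}(K,L_n)\gr\frac{n^{3/4-1/t}}{46\,t}.\leqno(3.6)$$
The choice $K=P_{n,t}$ gives (1.2). The choice $K=K_n$, $t=\lceil\log n\rceil$ gives the lower bound in (1.1).

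For the upper bound, note that $n-d^2\ls2d$. So $\|x\|_{K_n}$ is a sum of at most $3d$ non-negative numbers whose squares add up to $\|x\|_2^2$. Hence $d_{BM}(K_n,B_2^n)\ls\sqrt{3d}$, and the factor $3$ is not needed when $n=d^2$. By John's theorem $d_{BM}(B_2^n,L_n)\ls\sqrt n$, and (1.1) follows. $\hfill\Box$

\section{Mutually incomparable sets of vectors}

For Theorem 1.3 we need six sets of unit vectors, none of which can be made to correlate with another by a contraction. Lemma 3.1 handles a pair of codes when the target is the smaller one. When the target is the larger one, its power sum has too many terms. The next lemma shows that only a few of them matter, provided that the vectors of the target are almost orthogonal.

\begin{lemma}
Let $\W$ be a finite symmetric set of unit vectors in $\R^m$ such that $|\langle w,w'\rangle|\ls\mu$ whenever $w'\ne\pm w$. Let $u$ be a random element of $\V(\ell,t)$. Then for every contraction $W:\R^\ell\to\R^m$,
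$$\E\max_{w\in\W}\langle Wu,w\rangle\ls\sqrt{2t}\ \ell^{-\frac12+\frac1t}+\ell^{-\frac12}+\big(\mu\sqrt\ell\,\big)^{\frac12}.\leqno(4.1)$$
\end{lemma}

\noindent{\it Proof.} For each value of $u$ fix a vector $w(u)\in\W$ at which the maximum is attained. Call $w\in\W$ {\it frequent} if $\mathbb P(w(u)=\pm w)\gr\ell^{-2}$. Let $\chi(u)=0$ if $w(u)$ is frequent, and $\chi(u)=1$ otherwise. There are at most $\ell^2$ pairs $\pm w$ of frequent vectors. By Lemma 3.1 and (2.2),
$$\E\,(1-\chi(u))\langle Wu,w(u)\rangle\ls\ell^{\frac1t}\sqrt{2t/\ell}.\leqno(4.2)$$

For the remaining part consider the $m\times\ell$ matrix $M=\E\,\chi(u)\,w(u)\otimes u$. By (2.1),
$$\E\,\chi(u)\langle Wu,w(u)\rangle=\tr(W^*M)\ls\sqrt\ell\,\|M\|_{HS}.\leqno(4.3)$$
If $u'$ is an independent copy of $u$, then
$$\|M\|_{HS}^2=\E\,\chi(u)\chi(u')\langle u,u'\rangle\langle w(u),w(u')\rangle.$$
The event that $\chi(u)=1$ and $w(u')=\pm w(u)$ has probability at most $\ell^{-2}$. Outside this event the integrand is at most $\mu|\langle u,u'\rangle|$. Since $\E\langle u,u'\rangle^2=1/\ell$, we get
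$$\|M\|_{HS}^2\ls\ell^{-2}+\mu\,\ell^{-1/2}.$$
Together with (4.2) and (4.3), this proves (4.1). $\hfill\Box$

\smallskip
From now on $b=2^k$ and $m=b^6$. For $1\ls j\ls6$, divide the coordinates of $\R^m$ into $b^{6-j}$ consecutive blocks of length $b^j$, and place a copy of $\V(b^j,10)$ in each block. Let $\W_j$ be the union of these copies. It consists of at most $b^{6+9j}$ pairs of opposite unit vectors.

A random element $u$ of $\W_j$ is obtained by choosing a block uniformly and then a random element of its copy. By Lemma 2.2, $\E\,u\otimes u=I/m$.

\begin{proposition}
Let $i\ne j$, and let $u$ be a random element of $\W_j$. Then for every contraction $W$ on $\R^m$,
$$\E\max_{w\in\W_i}\langle Wu,w\rangle\ls10\,b^{-1/4}.\leqno(4.4)$$
\end{proposition}

\noindent{\it Proof.} Conditioning on the block, we may assume that $u$ is a random element of $\V(b^j,10)$ and that $W$ is a contraction from $\R^{b^j}$ to $\R^m$.

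Suppose first that $i<j$. Then $j\gr2$, and $\W_i$ consists of at most $b^{9j-3}$ pairs. By Lemma 3.1 and (2.2), the left hand side of (4.4) is at most
$$b^{\frac{9j-3}{20}}\sqrt{20}\ b^{-\frac j2}=\sqrt{20}\ b^{-\frac{j+3}{20}}\ls\sqrt{20}\ b^{-\frac14}.$$

Now suppose that $i>j$. Vectors from different blocks are orthogonal. So, by Lemma 2.1(ii), we may apply Lemma 4.1 with $\W=\W_i$, $\mu=20\,b^{-i/2}$, $\ell=b^j$ and $t=10$. Here $\mu\sqrt\ell\ls20\,b^{-1/2}$ and $\ell\gr b$. The right hand side of (4.1) is therefore at most
$$\sqrt{20}\,b^{-2/5}+b^{-1/2}+\sqrt{20}\,b^{-1/4}\ls10\,b^{-1/4},$$
as claimed. $\hfill\Box$

\section{Estimates for operators and projections}

We will place the six sets $\W_j$ in six subspaces of $\R^{2m}$. By Proposition 4.2, a bounded operator must almost preserve each of these subspaces. They are chosen so that this forces the operator to be almost scalar.

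Put $r=6k$, so that $m=2^r$, and identify $\R^m$ with the space of real functions on $\F_2^r$. Define orthogonal maps by $U_3=I$ and
$$(U_4f)(x)=f(x+e_1),\qquad(U_5f)(x)=(-1)^{x_1}f(x),\qquad(U_6f)(x)=f(x_2,\dots,x_r,x_1).$$
Let $n=2m$, and define isometric embeddings of $\R^m$ into $\R^n=\R^m\oplus\R^m$ by
$$\iota_1f=(f,0),\qquad\iota_2f=(0,f),\qquad\iota_jf=\tfrac1{\sqrt2}(f,U_jf)\quad(3\ls j\ls6).$$
The polytope of Theorem 1.3 is
$$Q=Q_n:=\co\bigcup_{j=1}^6\iota_j(\W_j).\leqno(5.1)$$
It is a symmetric convex body with at most $12\,b^{60}=12\,m^{10}\ls n^{10}$ vertices.

\begin{lemma}
Let $F_j$ be the orthogonal complement of $\iota_j(\R^m)$ in $\R^n$. For every linear map $T$ on $\R^n$ and every $1\ls j\ls6$,
$$\|P_{F_j}T\iota_j\|_{S_1}\ls50\,m^{23/24}\,\|T\|_Q.\leqno(5.2)$$
\end{lemma}

\noindent{\it Proof.} Let $u$ be a random element of $\W_j$, so that $T\iota_ju\in\|T\|_QQ$. Let $W:\R^m\to F_j$ be a contraction. Then $Wu$ is orthogonal to $\iota_j(\W_j)$, and hence
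$$h_Q(Wu)\ls\sum_{i\ne j}\max_{w\in\W_i}\langle\iota_i^*Wu,w\rangle.$$
Each $\iota_i^*W$ is a contraction on $\R^m$. By Proposition 4.2,
$$\E\,h_Q(Wu)\ls50\,b^{-1/4}=50\,m^{-1/24}.$$
Now (5.2) follows from Lemma 3.2. $\hfill\Box$

\begin{lemma}
Let $A$ be a linear map on $\R^m$ with $\|A-U_j^*AU_j\|_{S_1}\ls\delta$ for $j=4,5,6$. Then
$$\Big\|A-\frac{\tr A}m\,I\Big\|_{S_1}\ls3r\delta.\leqno(5.3)$$
\end{lemma}

\noindent{\it Proof.} For $y,z\in\F_2^r$ put $(V_{y,z}f)(x)=(-1)^{\sum_sz_sx_s}f(x+y)$. Conjugating $U_4$ and $U_5$ by the powers of $U_6$ gives the corresponding maps for each of the $r$ coordinates, and $U_6^r=I$. It follows that every $V_{y,z}$ is, up to sign, of the form
$$\prod_{s=1}^r\big(U_4^{\alpha_s}U_5^{\beta_s}U_6\big),\qquad\alpha_s,\beta_s\in\{0,1\}.$$
This product has at most $3r$ factors. The function $V\mapsto\|A-V^*AV\|_{S_1}$ is subadditive on the orthogonal group, so
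$$\|A-V_{y,z}^*AV_{y,z}\|_{S_1}\ls3r\delta.$$
Averaging $V_{y,z}^*AV_{y,z}$ over $z$ removes the off-diagonal entries, and averaging over $y$ then makes the diagonal entries equal. The average is thus $\frac{\tr A}mI$, and (5.3) follows from the triangle inequality. $\hfill\Box$

\medskip
\noindent{\it Proof of Theorem 1.3:} Denote the right hand side of (5.2) by $\eta$, and write
$$T=\begin{pmatrix}T_{11}&T_{12}\\T_{21}&T_{22}\end{pmatrix}$$
with respect to $\R^m\oplus\R^m$. Lemma 5.1 with $j=1,2$ gives $\|T_{21}\|_{S_1}\ls\eta$ and $\|T_{12}\|_{S_1}\ls\eta$.

For $j\gr3$, the map $f\mapsto\frac1{\sqrt2}(f,-U_jf)$ is an isometry of $\R^m$ onto $F_j$. So (5.2) reads
$$\tfrac12\big\|T_{11}+T_{12}U_j-U_j^*T_{21}-U_j^*T_{22}U_j\big\|_{S_1}\ls\eta,$$
and therefore $\|T_{11}-U_j^*T_{22}U_j\|_{S_1}\ls4\eta$. The case $j=3$ gives $\|T_{11}-T_{22}\|_{S_1}\ls4\eta$. Hence
$$\|T_{11}-U_j^*T_{11}U_j\|_{S_1}\ls8\eta,\qquad j=4,5,6.$$
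By Lemma 5.2, $\|T_{11}-\alpha I\|_{S_1}\ls24r\eta$, where $\alpha=\tr T_{11}/m$. Adding up the four blocks, we get
$$\|T-\alpha I\|_{S_1}\ls24r\eta+(24r\eta+4\eta)+2\eta\ls49r\eta.$$
Since $r\ls\log_2n$, this is (1.3).

Now let $P$ be a projection of rank $s$. By Weyl's inequality, the trace norm of a matrix is at least the sum of the moduli of its eigenvalues. So for every $\alpha\in\R$,
$$\|P-\alpha I\|_{S_1}\gr s|1-\alpha|+(n-s)|\alpha|\gr\min\{s,n-s\}.$$
With (1.3) this gives (1.4). Every basis has a partial sum projection of rank $n/2$, and the bound for the basis constant follows. $\hfill\Box$

\section{Concluding remarks}

Theorem 1.1 says that, up to a logarithm, the route from $K_n$ to $L_n$ through the Euclidean ball is a shortest one. The same is true for the other Schatten classes with $1\ls p\ls2$. This gives explicit pairs for every exponent between $1/2$ and $3/4$.

\begin{proposition}
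Let $n=d^2\gr4$ and $1\ls p\ls2$, and let $B(S_p^d)$ be the unit ball of the Schatten $p$-norm on $M_d$. Then
$$c\,\frac{n^{\frac14+\frac1{2p}}}{\log n}\ls d_{BM}(B(S_p^d),L_n)\ls n^{\frac14+\frac1{2p}}.$$
\end{proposition}

\noindent{\it Proof.} By H\"older's inequality, $d_{BM}(K_n,B(S_p^d))\ls d^{1-1/p}$ and $d_{BM}(B(S_p^d),B_2^n)\ls d^{1/p-1/2}$. The lower bound follows from the first estimate and Theorem 1.1. The upper bound follows from the second estimate and John's theorem. $\hfill\Box$

\smallskip
To improve the exponent $3/4$ one has to replace $K_n$ by a body which is farther from the ball. Natural candidates are the convex hulls of the unit product vectors in $(\R^d)^{\otimes s}$, $s\gr3$. The proof of Proposition 3.3 extends to them, but we have no substitute for Proposition 3.5 which improves the exponent.

\smallskip
\noindent{\bf Question 1:} Given $\varepsilon>0$, are there explicit symmetric convex bodies in $\R^n$ at distance at least $n^{1-\varepsilon}$ for all large $n$?
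\smallskip

We have not tried to optimize the exponent in Theorem 1.3. The main loss comes from fitting six different block lengths below $m$.

\smallskip
\noindent{\bf Question 2:} Are there explicit $n$-dimensional spaces with basis constant at least $n^{1/2-\varepsilon}$?
\smallskip

Finally, our lower bounds need both bodies to be chosen with care. They give nothing beyond $\sqrt n$ when one of the bodies is the cube.

\smallskip
\noindent{\bf Question 3:} Is there an explicit sequence of symmetric convex bodies $D_n\subset\R^n$ for which $d_{BM}(D_n,[-1,1]^n)/\sqrt n$ is unbounded?

\begin{thebibliography}{99}

\bibitem{ABI} N. Alon, L. Babai and A. Itai, {\it A fast and simple randomized parallel algorithm for the maximal independent set problem}, J. Algorithms {\bf 7} (1986), 567--583.

\bibitem{Ba} A. Barvinok, {\it Approximating a norm by a polynomial}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. {\bf 1807}, Springer, 2003, 20--26.

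\bibitem{Br} S. Brenner, {\it Endomorphism algebras of vector spaces with distinguished sets of subspaces}, J. Algebra {\bf 6} (1967), 100--114.

\bibitem{GMP} D. Galicer, M. Merzbacher and D. Pinasco, {\it Asymptotic estimates for the largest volume ratio of a convex body}, Rev. Mat. Iberoam. {\bf 37} (2021), 2347--2372.

\bibitem{G1} E. D. Gluskin, {\it The diameter of the Minkowski compactum is roughly equal to $n$}, Funktsional. Anal. i Prilozhen. {\bf 15} (1981), 72--73.

\bibitem{G2} E. D. Gluskin, {\it Finite-dimensional analogues of spaces without a basis}, Dokl. Akad. Nauk SSSR {\bf 261} (1981), 1046--1050.

\bibitem{HM} U. Haagerup and M. Musat, {\it On the best constants in noncommutative Khintchine-type inequalities}, J. Funct. Anal. {\bf 250} (2007), 588--624.

\bibitem{KPZ} A. Koldobsky, G. Paouris and M. Zymonopoulou, {\it Isomorphic properties of intersection bodies}, J. Funct. Anal. {\bf 261} (2011), 2697--2716.

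\bibitem{LS} M. Lassak and S. J. Szarek, {\it Banach--Mazur distance and related methods of comparing convex bodies}, arXiv:2611.21947 (2026).

\bibitem{LN} R. Lidl and H. Niederreiter, {\it Finite Fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{LP} F. Lust-Piquard and G. Pisier, {\it Non commutative Khintchine and Paley inequalities}, Ark. Mat. {\bf 29} (1991), 241--260.

\bibitem{Sz1} S. J. Szarek, {\it The finite dimensional basis problem with an appendix on nets of Grassmann manifolds}, Acta Math. {\bf 151} (1983), 153--179.

\bibitem{Sz2} S. J. Szarek, {\it On the existence and uniqueness of complex structure and spaces with ``few'' operators}, Trans. Amer. Math. Soc. {\bf 293} (1986), 339--353.

\bibitem{Sz3} S. J. Szarek, {\it Convexity, complexity, and high dimensions}, Proceedings of the International Congress of Mathematicians (Madrid, 2006), Vol. II, 1599--1621.

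\bibitem{TJ1} N. Tomczak-Jaegermann, {\it The Banach--Mazur distance between symmetric spaces}, Israel J. Math. {\bf 46} (1983), 40--66.

\bibitem{TJ2} N. Tomczak-Jaegermann, {\it Banach--Mazur Distances and Finite-Dimensional Operator Ideals}, Longman, 1989.

\end{thebibliography}

\end{document}
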